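# Non-positive immersions, coherence and the second $L^2$-Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Wise's conjecture that the fundamental group of a 2-complex with non-positive immersions is coherent, and we prove that its second $L^2$-Betti number vanishes. More generally, every locally indicable group of cohomological dimension two with vanishing second $L^2$-Betti number is coherent. We also show that the higher $L^2$-homology of a locally indicable group is carried by finitely generated subgroups with vanishing first $L^2$-Betti number, and that the first $L^2$-Betti number does not depend on the characteristic.

## 1. Introduction

Groups are countable, and 2-complexes are connected and combinatorial. A group is *coherent* if its finitely generated subgroups are finitely presented. It is *homologically coherent* if they are of type $\mathrm{FP}_2$.

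A 2-complex $Y$ has *non-positive immersions* if every finite 2-complex $C$ that immerses in $Y$ has $\chi(C)\le0$ or $\pi_1C=1$. A *tower* is a finite composite of inclusions of subcomplexes and covering maps. Following [CW], $Y$ has *non-positive towers* if for every tower $C\to Y$ with $C$ finite, either $\chi(C)\le 0$ or $C$ is contractible.

Wise conjectured that non-positive immersions imply coherence [W1, Conjecture 12.11], [W2, Conjecture 1.10]. Following a suggestion of Gromov, he also proposed that non-positivity corresponds to the vanishing of $b_2^{(2)}$ [W1, §16]. Avramidi and Lück [AL] study a tower form of this proposal. See also [JL, Question 2 and Conjecture 3] and [FLS, Conjecture 1.1].

### Previous results

- Jaikin-Zapirain and Linton [JL] proved *homological* coherence for fundamental groups of complexes with non-positive immersions. They proved the same for locally indicable groups with $\operatorname{cd}\le2$ and $b_2^{(2)}=0$. They deduced coherence when a hierarchy is already available, notably for one-relator groups.
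- For finitely generated virtually RFRS groups of dimension two, coherence, the vanishing of $b_2^{(2)}$, and virtually having non-positive immersions are equivalent. This is due to Kielak–Linton [KL], Fisher [Fi] and Fisher–Linton–Sánchez-Peralta [FLS]. Related results for residually poly-$\mathbb Z$ groups are in [FS].
- Avramidi and Lück [AL] proved that $b_2^{(2)}=0$ forces towers to be non-positive when the groups involved are residually (amenable and locally indicable).

### New results

**Theorem A.** *If a 2-complex $Y$ has non-positive immersions or non-positive towers, then $\pi_1Y$ is coherent and $b_2^{(2)}(\pi_1Y)=0$.*

This follows from two theorems about locally indicable groups. Neither has a residual hypothesis.

**Theorem B.** *A locally indicable group $G$ with $\operatorname{cd}G\le2$ and $b_2^{(2)}(G)=0$ is coherent.*

By the remark after [JL, Theorem 1.2], local indicability can be replaced here by the strong Atiyah conjecture. For such groups this answers the finite presentability question of [AL, §6].

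Let $D$ be the Linnell division ring of $G$, recalled in §2. For $H\le G$ put $h_n(H)=H_n(H;D)$, a $D$-vector space of dimension $b_n^{(2)}(H)$. Call $K\le H$ *independent in $H$* if $h_1(K)\to h_1(H)$ is injective.

**Theorem C.** *Let $G$ be locally indicable, and let $n\ge2$.*

1. *Every finitely generated $H\le G$ lies in a finitely generated subgroup $K$ that is independent in $G$ and for which $h_1(H)\to h_1(K)$ is onto.*
2. *The map $\bigoplus_P h_n(P)\to h_n(G)$ is an isomorphism, where $P$ runs over the conjugacy classes of subgroups that are maximal subject to $b_1^{(2)}(P)=0$.*
3. *If $b_n^{(2)}(G)\neq0$, there is a finitely generated $K\le G$ such that $b_1^{(2)}(K)=0$ and $h_n(K)\to h_n(G)$ is non-zero.*

Part 1 is $L^2$-subgroup rigidity. It was known for free groups [J2] and for torsion-free virtually free-by-cyclic groups [JKS]. It solves [JKS, Problem 2] for all locally indicable groups. The subgroups in part 2 were studied by Peterson and Thom [PT].

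Our last theorem proves the conjecture that closes [AL, §4], in every case where the invariants of that paper are defined.

**Theorem D.** *Let $G$ be finitely generated and locally indicable. Let $k$ be a field such that $kG$ has a Hughes-free division ring $D_k$. Then $\dim_{D_k}H_1(G;D_k)=b_1^{(2)}(G)$.*

We do not prove that $b_2^{(2)}=0$ implies non-positive towers. That statement contains an open case of Whitehead's asphericity conjecture. Also, towers in [AL] use only regular covers. For that variant of the hypothesis, our vanishing result needs an extra assumption (Remark 6.1).

### Method

A $D$-valued cochain can be expanded as a Laurent series along a homomorphism to $\mathbb Z$. After a finite tower, its coefficients are simpler than the cochain itself. The difficulty is that one cochain produces arbitrarily many coefficients. We therefore prove statements about a single cochain that hold for all subgroups at once. Such statements can be applied to the coefficients one after another.

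Induction on the complexity of rational expressions comes from Hughes [Hu], Dicks–Herbera–Sánchez [DHS] and Jaikin-Zapirain–López-Álvarez [JLA]. Tower arguments go back to Papakyriakopoulos and Howie [Ho].

## 2. The Linnell division ring

Let $G$ be locally indicable. By [JLA], the division closure $D$ of $\mathbb QG$ in the algebra of affiliated operators is a division ring. For $H\le G$, let $D_H$ be the division subring generated by $\mathbb QH$. For a left $\mathbb QH$-module $M$ put
$$T_n(H;M)=\operatorname{Tor}_n^{\mathbb QH}(D,M).$$
Thus $h_n(H)=T_n(H;\mathbb Q)$, and $h_0(H)=0$ if $H\ne1$. We use two standard facts (see [JL, §2.3]).

**(D1)** Representatives of distinct cosets $gH$ are right linearly independent over $D_H$. The same holds with left and right exchanged.

**(D2)** If $H=N\rtimes\langle t\rangle$ with $t\neq 1$, then $D_H$ is the Ore division ring of the skew Laurent ring $R=D_N[t^{\pm1}]$. Hence $D_H\subset D_N((t))$. We write $d=\sum_l\pi_l(d)t^l$, where the maps $\pi_l:D_H\to D_N$ are left $D_N$-linear.

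In (D2), $D$ is flat over $R=D_N\otimes_{\mathbb QN}\mathbb QH$. Therefore
$$T_n(H;M)=D\otimes_R\operatorname{Tor}_n^{\mathbb QN}(D_N,M),\qquad\text{and } T_n(N;M)\to T_n(H;M)\text{ is onto.}\tag{2.1}$$

## 3. An induction for cochains

### Rational expressions

We define formal *sums* and *monomials* recursively. A sum is a finite formal sum of monomials. A monomial is a formal product
$$\mu=\lambda\, g\,u_1^{-1}\cdots u_m^{-1}\qquad(\lambda\in\mathbb Q,\ g\in G,\ m\ge0),$$
and $g$ is its *head*. Each $u_j$ must be a previously constructed sum that has non-zero value in $D$ and has a term with head $1$. The *source* of $\mu$ is the finitely generated subgroup generated by the group elements occurring, at any depth, in $u_1,\dots,u_m$.

Using the natural sum $\oplus$ of ordinals, define
$$\rho(\mu)=\bigoplus_j\omega^{|u_j|},\qquad \Big|\sum_i\mu_i\Big|=\bigoplus_i\omega^{\rho(\mu_i)}.$$
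Call $\rho(\mu)$ the *rank*. The natural sum is strictly monotone, and a finite natural sum of ordinals below $\omega^\gamma$ is below $\omega^\gamma$. So $|u|$ drops when a term is deleted or is replaced by finitely many terms of smaller rank.

By conjugating to move heads to the left, we can write a product $\mu\mu'$ as a monomial of rank $\rho(\mu)\oplus\rho(\mu')$. If $u$ has non-zero value and a term with head $g$, then $u^{-1}=(g^{-1}u)^{-1}g^{-1}$ can be written as a monomial of rank $\omega^{|u|}$. Thus every element of $D$ is the value of a sum.

Let $H=N\rtimes\langle t\rangle$, and consider monomials all of whose group elements lie in $H$. Call one *homogeneous of degree $l$* if its source lies in $N$ and its head lies in $Nt^l$. Its value then lies in $D_Nt^l$.

**Lemma 3.1.** *If such a monomial $\mu$ is not homogeneous, then each component $\pi_l(\mu)t^l$ is a sum of homogeneous monomials of degree $l$ and rank less than $\rho(\mu)$.*

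*Proof.* We induct on the construction of $\mu$. Consider a factor $u^{-1}$ such that $u$ involves an element outside $N$. There is at least one. Since $u$ has a term with head $1$, either it has an inhomogeneous term or it has homogeneous terms of different degrees. In both cases, by induction, each component of $u$ is the value of a sum $u_{(l)}$ of homogeneous monomials of degree $l$, with $|u_{(l)}|<|u|$.

Let $u_{(p)}$ be the lowest component with non-zero value. Then
$$u^{-1}=\sum_{n\ge0}\Big(-u_{(p)}^{-1}\sum_{l>p}u_{(l)}\Big)^nu_{(p)}^{-1}.$$
So each component of $u^{-1}$ is a finite sum of products of $u_{(p)}^{-1}$ and terms of the $u_{(l)}$. These are homogeneous monomials of rank less than $\omega^{|u|}$, and so are their products.

Any other factor $u_j^{-1}$ is already homogeneous, of rank $\omega^{|u_j|}$. Multiplying the factors proves the lemma. ∎

### Cochains and windows

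Let $H\le G$ act freely on a graph $X$, not necessarily connected, with invariantly oriented edges. Call $X$ *cofinite* if it has finitely many orbits of cells. Write $H_Y$ for the stabilizer of a component $Y$.

An *$H$-cochain* is a $\mathbb QH$-linear map from $C_1(X;\mathbb Q)$ to a left $D$-vector space. We evaluate cochains on paths by regarding paths as chains. For an edge $e$ and $d\in D$, let $[e,d]_H$ be the cochain that sends $he$ to $hd$ and vanishes on all other orbits.

On a cofinite graph, every $D$-valued cochain is a finite sum $\sum_i[e_i,\mu_i]_H$ with monomials $\mu_i$. Its *complexity* is the least possible value of $\bigoplus_i\omega^{\rho(\mu_i)}$.

For a finite subgraph $F$ put
$$H(F)=\langle\, h\in H: hF\cap F\ne\emptyset\,\rangle .$$
This generating set is finite, because the action is free. For $K=H(F)$,
$$HF\text{ is the disjoint union of the subgraphs }hKF,\quad hK\in H/K.\tag{3.1}$$
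If $F$ is connected, then $KF$ is a connected cofinite $K$-graph, and we call $(K,KF)$ a *window for $H$*. Any finite subset of $H_Y$, together with any finite subgraph of $Y$, is contained in a window.

### The set-up

Both inductions below concern a $D$-valued cochain $\alpha$ on a cofinite free $H$-graph $X$. Replacing $X$ by $G\times_HX$, we may assume $H=G$. This does not raise the complexity, and it retains the original components and their stabilizers.

Write $\alpha=\sum_i[e_i,\mu_i]_G$ so as to realize the complexity. Since $[e,g\mu]_G=[g^{-1}e,\mu]_G$, we may take all heads to be $1$. Put $E=\{e_i\}$, and let $\Sigma$ be the subgroup generated by the sources of the $\mu_i$.

For $\Sigma\le H\le G$ put $\alpha_H=\sum_i[e_i,\mu_i]_H$. This cochain is supported on $HE$ and takes values in $D_H$. Define the *translate* of a cochain by $(g\cdot\beta)(e)=g\beta(g^{-1}e)$. Then
$$\alpha_H=\sum_{hK\in H/K}h\cdot\alpha_K\qquad(\Sigma\le K\le H).\tag{3.2}$$
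The sum is finite on each chain, and by (D1) its terms lie in independent $\mathbb Q$-subspaces $hD_K$.

In each application we will choose a set $\mathcal R$ of paths consisting of finitely many $G$-orbits. Given $\mathcal R$, fix a finite subgraph $F$ containing:

- $E$, and $sE$ for each $s$ in a finite generating set of $\Sigma$;
- every path of $\mathcal R$ that traverses an edge of $E$.

**Lemma 3.2.** *There is a finite descending chain of subgroups containing $\Sigma$, from $G$ to a subgroup $J$, in which every step $H\ge K$ is of one of two types:*

- *a **cut step**, where $K=H(F)$;*
- *a **cyclic step**, where $H=K\rtimes\mathbb Z$.*

*Moreover, either $J=1$, or $J=N\rtimes\langle t\rangle$ and the following holds. For every window $(B,Z)$ for $N$ and every $l$, the $B$-cochain $\pi_l\circ\alpha_J|_Z$ has smaller complexity than $\alpha$.*

*Proof.* Start with $H=G$ and pass to $H(F)$, which contains $\Sigma$ by the choice of $F$. If $H(F)=1$, stop. Otherwise local indicability gives $H(F)=N\rtimes\langle t\rangle$. If $\Sigma\not\le N$, stop. If $\Sigma\le N$, repeat with $N$ in place of $H$.

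The finite set $\{h\in H:hF\cap F\neq\emptyset\}$ generates $H(F)$, so it shrinks strictly when $H$ is replaced by $N$. Hence the process stops, at a group $J$.

Suppose $J\ne1$. For each $i$, the set $\{h\in J:he_i\in Z\}$ is a finite union of cosets $Bh$. By (3.1) applied to the window, these lie in distinct cosets of $N$. We have
$$\pi_l\circ\alpha_J|_Z=\sum_i\sum_{Bh}[he_i,\pi_l(h\mu_i)]_B .$$

If the source of $\mu_i$ lies in $N$, only the coset with $h\in Nt^l$ can contribute. It contributes the single monomial $h\mu_it^{-l}$, of rank $\rho(\mu_i)$. Otherwise, by Lemma 3.1, the total contribution of $\mu_i$ consists of finitely many monomials of smaller rank. The second case occurs for some $i$, because $\Sigma\not\le N$. ∎

## 4. Coherence

Let $\mathcal H$ be the smallest class of groups that contains the trivial group, and contains $L$ whenever one of the following holds:

- all finitely generated subgroups of $L$ are in $\mathcal H$;
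- $L$ acts on a tree with vertex stabilizers in $\mathcal H$.

By [JL, Theorem 1.3], a homologically coherent group acting on a tree with coherent vertex stabilizers is coherent. Hence every homologically coherent group in $\mathcal H$ is coherent.

Let $w\in H^2(H;M)$. Call a subgroup *$w$-null* if $w$ restricts to zero on it. Call $w$ *removable* if, for every $L\le H$,
$$\text{all $w$-null subgroups of $L$ are in }\mathcal H\quad\Longrightarrow\quad L\in\mathcal H .$$

**Lemma 4.1.**

*(a) The zero class is removable. So are restrictions and conjugates of removable classes, and their images under maps of coefficients.*

*(b) A sum of two removable classes is removable.*

*(c) A class is removable if it is removable on every finitely generated subgroup, or on every vertex stabilizer of an action on a tree. In particular, it suffices that it be removable on the kernel of a homomorphism to $\mathbb Z$.*

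*Proof.* Parts (a) and (c) are immediate from the definitions. For (b), let $w,w'$ be removable, and suppose that all $(w+w')$-null subgroups of $L$ are in $\mathcal H$. Let $L'\le L$ be $w$-null. Every $w'$-null subgroup of $L'$ is $(w+w')$-null, so $L'\in\mathcal H$ by removability of $w'$. Now $L\in\mathcal H$ by removability of $w$. ∎

Call a $D$-valued $H$-cochain $\alpha$ *almost exact* if it sends all 1-cycles into $\mathbb QG$. For a component $Y$ we have an exact sequence of $\mathbb QH_Y$-modules
$$0\to Z_1(Y)\to C_1(Y)\to C_0(Y)\to\mathbb Q\to0.$$
So $\alpha|_{Z_1(Y)}$ defines a class in $H^2(H_Y;\mathbb QG)$. This construction commutes with restriction to a subgroup and a connected subgraph invariant under that subgroup. Call $\alpha$ *removable* if its class is removable for every component.

**Proposition 4.2.** *Let $G$ be locally indicable and homologically coherent. Every almost exact cochain on a cofinite free graph is removable.*

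*Proof.* We induct on complexity and use the set-up of §3. The stabilizer of a component of $X$ is finitely generated, hence of type $\mathrm{FP}_2$. So we can take $\mathcal R$ to be finitely many orbits of closed paths that span $Z_1(X)$.

By (3.2) and (D1), each $\alpha_H$ sends cycles into $\mathbb QH$. We show that $\alpha_H$ is removable for every $H$ in the chain of Lemma 3.2, working upwards.

*The bottom group.* The case $J=1$ is trivial. Otherwise let $(B,Z)$ be a window for $N$. Each $\pi_l\circ\alpha_J|_Z$ is almost exact, and is removable by induction. Since $B$ is of type $\mathrm{FP}_2$, the module $Z_1(Z)$ is finitely generated. On it, therefore,
$$\alpha_J=\sum_l(\pi_l\circ\alpha_J)\,t^l$$
is a finite sum. Right multiplication by $t^l$ is a map of coefficients, so Lemma 4.1(a),(b) shows that $\alpha_J$ is removable on the window. By Lemma 4.1(c), the class of $\alpha_J$ on a component $Y$ is removable on $N_Y$, and then on $J_Y$.

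*A cyclic step $H=K\rtimes\langle t\rangle$.* By (3.2), $\alpha_H=\sum_lt^l\cdot\alpha_K$. Each term is a removable $K$-cochain, and only finitely many are non-zero on a given window for $K$. We conclude as before.

*A cut step $K=H(F)$.* Let $Y$ be a component. Attach 2-cells along the paths of $\mathcal R$ in $Y$, obtaining a complex $\hat Y$ with $H_1(\hat Y;\mathbb Q)=0$. It is the union of two $H_Y$-invariant subcomplexes:

- $Y_1$, consisting of $HF\cap Y$ and the 2-cells whose boundaries traverse an edge of $HE$;
- $Y_2$, consisting of all vertices, the edges outside $HE$, and the remaining 2-cells.

Form the bipartite graph whose vertices are the components of $Y_1$ and of $Y_2$, and whose edges are the components of $Y_1\cap Y_2$. The Mayer–Vietoris sequence shows that this graph is a tree.

The cochain $\alpha_H$ vanishes on $Y_2$, so its class vanishes on the stabilizer of each component of $Y_2$. By (3.1), the 1-skeleton of a component of $Y_1$ is an $H$-translate of a component $C$ of $KF$. The stabilizer of $C$ in $H$ lies in $K$, and $\alpha_H=\alpha_K$ on $C$. So the class is removable on every vertex stabilizer of the tree, and Lemma 4.1(c) applies. ∎

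**Proof of Theorem B.** By [JL, Theorem 1.2], $G$ is homologically coherent. So it suffices to show that $G\in\mathcal H$.

For a projective $\mathbb QG$-module $P$ and $H\le G$, the map $D_H\otimes_{\mathbb QH}P\to D\otimes_{\mathbb QG}P$ is injective by (D1). Applied to a projective resolution of length two, this gives $h_2(H)=0$. We may therefore assume that $G$ is finitely generated.

Let $Y$ be a cofinite Cayley graph and put $M=Z_1(Y)$. This is a finitely generated projective $\mathbb QG$-module. The map
$$D\otimes_{\mathbb QG}M\to D\otimes_{\mathbb QG}C_1(Y)$$
has kernel $h_2(G)=0$. Hence every homomorphism $M\to\mathbb QG$ extends to a cochain $C_1(Y)\to D$, which is almost exact. By Proposition 4.2, every class in $H^2(G;\mathbb QG)$ is removable.

The identity of $M$ is a finite sum of composites $M\to\mathbb QG\to M$. By Lemma 4.1, its class $w\in H^2(G;M)$ is removable.

If $L$ is $w$-null, then $M\to C_1(Y)$ splits over $\mathbb QL$, so $\operatorname{cd}_{\mathbb Q}L\le1$. By Dunwoody's theorem [Du], $L$ acts on a tree with finite stabilizers. These are trivial, so $L\in\mathcal H$. Removability of $w$ now gives $G\in\mathcal H$. ∎

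## 5. Affine actions

In this section $G$ is any locally indicable group. Write $b(H)=b_1^{(2)}(H)$. For a non-empty set $S$, let $I[S]$ be the kernel of the augmentation $\mathbb QS\to\mathbb Q$.

Consider triples $(H,S,A)$, where $H\le G$, $A$ is an $H$-set, and $S\subset A$ is non-empty and invariant. Call the triple *good* if it satisfies the following two conditions.

**(G1)** For all $L\le H$ and $n\ge1$, the map $T_n(L;I[S])\to T_n(L;I[A])$ is zero.

**(G2)** If $L\le H$ is finitely generated and $x\in S$, then every finite subset of the stabilizer $L_x$ lies in a finitely generated subgroup of $L_x$ that is independent in $L$.

Since $\mathbb QS$ is a direct summand of $\mathbb QA$, (G1) forces $T_1(L;I[S])\to T_1(L;\mathbb QS)$ to vanish. By the long exact sequence and Shapiro's lemma,
$$\bigoplus_{x\in L\backslash S}h_1(L_x)\longrightarrow h_1(L)\quad\text{is injective.}\tag{5.1}$$

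An *affine $H$-space* is a left $D$-vector space $W$ with an action $h*x=hx+c(h)$, where $c:H\to W$ is a cocycle.

**Theorem 5.1.** *If $W$ is an affine $H$-space, then every triple $(H,S,W)$ is good.*

### Closure properties

**Lemma 5.2.**

*(a) Triples with $H=1$ are good. Goodness is preserved by conjugating $H$, and by passing to subgroups of $H$ and non-empty invariant subsets of $S$. If $(H,S,A)$ is good and $f:A\to A'$ is equivariant and injective on $S$, then $(H,f(S),A')$ is good.*

*(b) If $(H,S,A)$ and $(H,S',A')$ are good, so is $(H,S\times S',A\times A')$.*

*(c) If all finite subsets of $H$ and $S$ are contained in good subtriples $(H',S',A)$, then $(H,S,A)$ is good.*

*Proof.* Part (a) is immediate, and (c) holds because homology commutes with direct limits.

For (G1) in (b), use the exact sequence
$$0\to\mathbb QA\otimes I[S']\to I[A\times S']\to I[A]\to0 .$$
A class in $T_n(L;I[S\times S'])$ dies in $T_n(L;I[A])$. So its image in $T_n(L;I[A\times S'])$ comes from
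$$T_n(L;\mathbb QA\otimes I[S'])=\bigoplus_{x\in L\backslash A}T_n(L_x;I[S']).$$
By (G1) for the subgroups $L_x$, it dies when $S'$ is enlarged to $A'$.

For (G2), let $\Phi\subset L_{(x,y)}$ be finite. Choose a finitely generated $K\le L_x$ that contains $\Phi$ and is independent in $L$. Then choose a finitely generated $K'\le K_y$ that contains $\Phi$ and is independent in $K$. The subgroup $K'$ is as required. ∎

**Lemma 5.3.** *If $H=N\rtimes\mathbb Z$ and $(N,S,A)$ is good, then $(H,S,A)$ is good.*

*Proof.* Condition (G1) follows from the surjectivity in (2.1), applied to $L\cap N\le L$. In particular (5.1) holds.

For (G2), let $L$ be finitely generated, put $K=L_x$, and let $\Phi\subset K$ be finite. By (5.1), $K$ is independent in $L$. So it suffices to find a finitely generated subgroup that contains $\Phi$ and is independent in $K$.

We may assume $L\not\le N$. Replace $N$ by $L\cap N$ and write $L=N\rtimes\langle t\rangle$. If $K\not\le N$, we replace $L$ by its finite index subgroup $NK$ and choose $t\in K$. If $K\cap N=1$, then $K$ is cyclic and there is nothing to prove, so assume $K\cap N\neq1$.

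Choose a non-trivial finitely generated $B_0\le N$ with $L=\langle B_0,t\rangle$, and put
$$B_m=\langle t^jB_0t^{-j}:0\le j\le m\rangle.$$
The HNN extensions $B_m*_{B_{m-1}}$ with stable letter $t$ form a sequence of epimorphisms with direct limit $L$. The first homology of the $m$-th one, with coefficients in $D$, is the cokernel of the Mayer–Vietoris map
$$\partial_m:h_1(B_{m-1})\to h_1(B_m).$$
These cokernels are finite-dimensional, so they eventually equal $h_1(L)$. Thus for large $m$,
$$b(B_m)-b(B_{m-1})=b(L)-\dim\ker\partial_m.\tag{5.2}$$

Put $R=D_N[t^{\pm1}]$ and $Q=H_1(L;R)=H_1(N;D_N)$. By (2.1), the $R$-module $Q$ has rank $b(L)$. If $\bar Q$ is a quotient of $Q$ of rank $r$, then
$$\dim_{D_N}\operatorname{im}\big(H_1(B_m;D_N)\to\bar Q\big)\ge rm-O(1).\tag{5.3}$$
Indeed, for some $m_0$ the image contains $r$ elements that are independent over $R$. For $m\ge m_0$ it contains their multiples by $1,t,\dots,t^{m-m_0}$.

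Comparing (5.2) with (5.3) for $\bar Q=Q$ gives three facts:

- $\partial_m$ is injective for large $m$;
- $b(B_m)=m\,b(L)+O(1)$;
- the kernel of $h_1(B_m)\to h_1(N)$ has dimension at most a constant $\kappa$.

*Case 1: $K\le N$.* The points $t^jx$ lie in distinct $N$-orbits. For large $m$, more than $\kappa$ values of $j$ satisfy $t^j\Phi t^{-j}\subset B_m$. By (5.1), the corresponding spaces $h_1((B_m)_{t^jx})$ are independent subspaces of $h_1(B_m)$. So one of them injects into $h_1(N)$.

For this $j$, apply (G2) to $B_m$, the point $t^jx$ and the set $t^j\Phi t^{-j}$. The resulting subgroup is independent in $N$. Conjugating back gives a finitely generated subgroup of $K$ that contains $\Phi$ and is independent in $N$, hence in $K$.

*Case 2: $t\in K$.* Put $U_m=K\cap B_m$, which is independent in $B_m$ by (5.1). The cokernel of $H_1(K;R)\to Q$ has rank $b(L)-b(K)$, and $H_1(U_m;D_N)$ maps to zero in it. So (5.3) gives
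$$b(U_m)\le m\,b(K)+O(1).$$
These numbers are integers. Hence $b(U_m)-b(U_{m-1})\le b(K)$ for infinitely many $m$.

Since $b(K)\le b(L)<\infty$, we may enlarge $\Phi$ so that $h_1(\langle\Phi\rangle)\to h_1(K)$ is onto. Take a large $m$ as above. Choose a non-trivial finitely generated $U'\le U_{m-1}$ such that $\Phi\subset\langle U',t\rangle$ and $h_1(U')\to h_1(U_{m-1})$ is onto. By (G2), choose a finitely generated $U''\le U_m$ that contains $U'$ and $tU't^{-1}$ and is independent in $B_m$.

The subgroup $K'=\langle U'',t\rangle\le K$ is a quotient of $U''*_{U'}$. The Mayer–Vietoris map $h_1(U')\to h_1(U'')$ has rank at least $b(U_{m-1})$, by naturality and the injectivity of $\partial_m$. Therefore
$$b(K')\le b(U'')-b(U_{m-1})\le b(U_m)-b(U_{m-1})\le b(K).$$
So the surjection $h_1(K')\to h_1(K)$ is an isomorphism. ∎

**Lemma 5.4.** *Let $\mathcal V$ be an $H$-set, and let $(S_v)_{v\in\mathcal V}$ be non-empty subsets of $S$ with $S_{hv}=hS_v$. Suppose that the bipartite graph on $S\sqcup\mathcal V$ joining $v$ to each point of $S_v$ is a tree. If every $(H_v,S_v,A)$ is good, then $(H,S,A)$ is good.*

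*Proof.* The tree condition gives $I[S]=\bigoplus_vI[S_v]$. So (G1) follows from Shapiro's lemma.

For (G2) we use Stallings folds. Let $L$ be finitely generated and let $\Phi\subset L_x$ be finite. A cofinite $L$-invariant subtree containing $x$ presents $L$ as the fundamental group of a finite bipartite graph of groups $\mathcal G$, with $L_x$ as a vertex group.

Consider compatible systems $\mathcal G'$ of finitely generated subgroups of the vertex and edge groups. Start with trivial edge groups, and with vertex groups large enough that $\Phi\subset\mathcal G'_x$ and $\pi_1\mathcal G'\to L$ is onto.

A *fold* takes an element of an edge group $\mathcal G_e$ that lies in the current vertex group at one end. It adjoins that element to $\mathcal G'_e$ and to the vertex group at the other end. A fold induces an epimorphism of fundamental groups.

The systems reachable by finitely many folds form a directed set, and no fold changes their union. So reduced words of the union remain reduced in $\mathcal G$, and the fundamental group of the union is $L$. By finite-dimensionality, after finitely many folds the map
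$$H_1(\pi_1\mathcal G';D)\to h_1(L)$$
is an isomorphism. It remains one after further folds.

Let $B$ be the current group at a vertex $v$ of type $\mathcal V$. For each incident edge $e$, the group $B\cap\mathcal G_e$ is the stabilizer in $B$ of a point of $S_v$. Distinct edges give points in distinct $B$-orbits. By (G2) for $S_v$, we can enlarge each $\mathcal G'_e$ inside $B\cap\mathcal G_e$ to a finitely generated subgroup independent in $B$. These enlargements are folds that do not change the vertex groups of type $\mathcal V$.

By (5.1), the map $\bigoplus_eh_1(\mathcal G'_e)\to h_1(B)$ is now injective at every vertex of type $\mathcal V$. Every edge has exactly one end of this type. The Mayer–Vietoris sequence therefore shows that $h_1(\mathcal G'_x)$ injects into $H_1(\pi_1\mathcal G';D)=h_1(L)$. ∎

### Proof of Theorem 5.1

Call an $H$-cochain $\eta$ with values in $W$ *exact* if it vanishes on closed paths. On each component $Y$ it is then the coboundary of a function $\phi:Y^0\to W$. This function is equivariant for a unique affine action of $H_Y$ on $W$. Call $\eta$ *good* if all the triples $(H_Y,\phi(Y^0),W)$ are good.

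Lemmas 5.2 and 5.3 give three rules.

1. Translates, restrictions and finite direct sums of good cochains are good.
2. Suppose $\eta$ is good, $f$ is $\mathbb QH$-linear, and $\eta$ vanishes on every path on which $f\circ\eta$ vanishes. Then $f\circ\eta$ is good.
3. If $H=N\rtimes\mathbb Z$, an exact $H$-cochain is good provided it is good on every window for $N$.

By Lemma 5.2(c), it suffices to prove the theorem when $H$ is finitely generated and $S$ has finitely many orbits. Then $S$ is the image of an equivariant map $\phi$ on the vertices of a connected cofinite free $H$-graph. The values of its coboundary span a finite-dimensional subspace of $W$. By rules 1 and 2, it remains to prove:

*Every exact $D$-valued cochain $\alpha$ on a cofinite free graph is good.*

We induct on complexity and use the set-up of §3. Call a path *null* if $\alpha$ vanishes on it. The space $D\otimes_{\mathbb QG}C_1(X)$ is finite-dimensional. So we can take $\mathcal R$ to be finitely many orbits of null paths that span the same subspace as all null paths.

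Call an $H$-cochain on $X$ a *solution* if it is supported on $HE$ and vanishes on $\mathcal R$. By (3.2) and (D1), each $\alpha_H$ is a solution.

Let $K\le H$, and let $\eta$ be a $K$-cochain with values in $W$ that is supported on finitely many $K$-orbits. Define an $H$-cochain by
$$(\operatorname{Ind}_K^H\eta)(e)=\sum_{hK\in H/K}h\otimes\eta(h^{-1}e)\ \in\ D\otimes_{D_K}W.$$
The $\mathbb Q$-subspaces $h\otimes W$ are independent by (D1). Multiplication $D\otimes_{D_K}W\to W$ carries this cochain to $\sum_{hK}h\cdot\eta$.

If an $H$-cochain $\eta$ is a solution, then $\operatorname{Ind}_H^G\eta$ vanishes on $\mathcal R$. By $D$-linearity it vanishes on all null paths, and by independence so does $\eta$. Thus
$$\text{every solution vanishes on all null paths, and in particular is exact.}\tag{5.4}$$

**Claim.** *For every $H$ in the chain of Lemma 3.2, $\alpha_H$ is the image under a $D$-linear map of an $H$-cochain that is a good solution.*

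For $H=G$, the claim, (5.4) and rule 2 show that $\alpha$ is good. We prove the claim by working up the chain.

*The bottom group.* We show that $\alpha_J$ itself is good. This is trivial if $J=1$. Otherwise let $(B,Z)$ be a window for $N$. The cochains $\pi_l\circ\alpha_J|_Z$ are exact, and they are good by induction.

The values of $\alpha_J|_Z$ span a finite-dimensional left $D_N$-space. Finitely many of the $\pi_l$ embed this space in some $D^m$, and the embedding has a $D_N$-linear left inverse. By rules 1 and 2, $\alpha_J$ is good on the window. By rule 3, it is good.

*A cyclic step $H=K\rtimes\langle t\rangle$.* Let $\eta$ be a good solution mapping to $\alpha_K$. Then $\operatorname{Ind}_K^H\eta$ is a solution, and it maps to $\alpha_H$ by (3.2).

On a window for $K$, it is the image of a finite direct sum of the good cochains $t^l\cdot\eta$ under the injective $\mathbb QK$-linear map
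$$(w_l)\longmapsto\sum_lt^l\otimes t^{-l}w_l.$$
So it is good by rules 1–3.

*A cut step $K=H(F)$.* Let $\eta$ be a good solution mapping to $\alpha_K$. Let $C_1,\dots,C_q$ represent the $K$-orbits of components of $KF$, with stabilizers $K_1,\dots,K_q$. By (3.1), they also represent the $H$-orbits of components of $HF$, with the same stabilizers.

Let $\eta_i$ equal $\eta$ on $C_i$ and zero elsewhere. A path of $\mathcal R$ that traverses an edge of $KE\cap C_i$ lies in $KF$, hence in $C_i$. So $\eta_i$ vanishes on $\mathcal R$. Therefore
$$\hat\eta=\bigoplus_i\operatorname{Ind}_{K_i}^H\eta_i$$
is a solution. It maps $D$-linearly to $\sum_{hK}h\cdot\eta$, and so to $\alpha_H$.

The cochain $\hat\eta$ vanishes outside $HF$. Its restriction to each component $C$ of $HF$ is good, by rules 1 and 2. Its values on distinct components $C$ lie in independent $\mathbb Q$-subspaces $W_C$.

Fix a component $Y$ of $X$, and let $\phi$ be a function on $Y^0$ with coboundary $\hat\eta$. Put $S=\phi(Y^0)$, and put $S_C=\phi(C^0)$ for each component $C\subset Y$ of $HF$. The incidence graph of Lemma 5.4 is connected, because $Y$ is connected and $\phi$ is constant along edges outside $HF$.

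An embedded cycle in the incidence graph would pass through points $x_0,x_1,\dots,x_m=x_0$. The differences $x_j-x_{j-1}$ would be non-zero, lie in distinct spaces $W_C$, and sum to zero. This contradicts independence. So the incidence graph is a tree, and Lemma 5.4 shows that $\hat\eta$ is good.

This proves the claim and the theorem. ∎

## 6. Proofs of Theorems C and A

**Proof of Theorem C.** (1) We may assume $H\ne1$. Choose a finitely generated $L\ge H$ such that $h_1(H)\to h_1(L)$ and $h_1(H)\to h_1(G)$ have the same kernel. Put
$$W=D\otimes_{\mathbb QL}I[L/H]=\operatorname{coker}\big(h_1(H)\to h_1(L)\big).$$
Give $W$ the affine action of the cocycle $c(g)=1\otimes(gH-H)$.

The stabilizer $L_0$ of $0$ contains $H$. The natural surjection $W\to D\otimes_{\mathbb QL}I[L/L_0]$ has an inverse, given by $1\otimes(gL_0-L_0)\mapsto c(g)$. So $h_1(L_0)$ and $h_1(H)$ have the same image in $h_1(L)$.

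By Theorem 5.1, there is a finitely generated $K$ with $H\le K\le L_0$ that is independent in $L$. Then $h_1(K)$ is identified with the image of $h_1(H)$ in $h_1(L)$. This image injects into $h_1(G)$ by the choice of $L$.

(2) Take $W=D\otimes_{\mathbb QG}I[G]$ with the cocycle $c(g)=1\otimes(g-1)$. Condition (G1) for $(G,W,W)$ says that $T_j(G;I[W])=0$ for $j\ge1$. Hence
$$\bigoplus_{x\in G\backslash W}h_j(G_x)\to h_j(G)$$
is bijective for $j\ge2$ and injective for $j=1$.

It remains to identify the stabilizers. For any $P\le G$, the space $h_1(P)$ is the kernel of multiplication $m_P:D\otimes_{\mathbb QP}I[P]\to D$. If $P=G_x$, then $c(g)=(1-g)x$ on $P$. So the natural map $D\otimes_{\mathbb QP}I[P]\to W$ factors through $m_P$. The injective map $h_1(P)\to h_1(G)$ is therefore zero, and $h_1(P)=0$.

Conversely, suppose $P\ne1$ and $h_1(P)=0$. Then $m_P$ is an isomorphism, so $c|_P$ is a coboundary and $P$ fixes a point. Each $g\ne1$ fixes exactly one point, since $1-g$ is invertible in $D$. So the non-trivial stabilizers are exactly the non-trivial maximal subgroups with $b_1^{(2)}=0$, and the orbits of their fixed points correspond to their conjugacy classes.

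(3) By (2), there are a subgroup $P$ with $h_1(P)=0$ and a finitely generated $H\le P$ such that $h_n(H)\to h_n(G)$ is non-zero. Apply (1) to $H\le P$. ∎

**Proof of Theorem A.** Put $G=\pi_1Y$. Towers are immersions. So under either hypothesis there is no tower $C\to Y$ with $C$ finite, $\chi(C)>0$ and $\pi_1C\ne1$.

We use the standard tower lifting lemma (cf. [Ho]). If $\Gamma$ is finitely presented, every homomorphism $\Gamma\to G$ factors as
$$\Gamma\twoheadrightarrow\pi_1C\to G$$
for some tower $C\to Y$ with $C$ finite.

To recall the construction, glue van Kampen diagrams for the relators to a subdivided rose. This gives a combinatorial map $P\to Y$ from a finite complex, with $\pi_1P$ a quotient of $\Gamma$. Alternately replace the target by the image of $P$ and by the cover corresponding to the image of $\pi_1P$. Each non-trivial cover increases the number of cells in the image of $P$, so the process stops.

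As Wise observed [W2], it follows that $G$ is locally indicable. Indeed, a non-trivial finitely generated subgroup with finite abelianization would be a quotient of a finitely presented $\Gamma$ with finite abelianization. The resulting $C$ would have $\chi(C)\ge1$ and $\pi_1C\ne1$.

Suppose $b_2^{(2)}(G)\ne0$, and take $K$ from Theorem C(3). Write $K$ as a direct limit of finitely presented groups along epimorphisms. Homology commutes with this limit, and the first homology groups are finite-dimensional. So some term $\Gamma$ satisfies
$$H_1(\Gamma;D)=0,\qquad H_2(\Gamma;D)\to h_2(G)\ \text{ is non-zero.}$$

Let $C$ be given by the lifting lemma. Then $H_1(C;D)=0$, because it is a quotient of $H_1(\Gamma;D)$. Also $H_2(\pi_1C;D)\ne0$, so $\pi_1C\neq1$ and $H_2(C;D)\ne0$. Hence
$$\chi(C)=\sum_j(-1)^j\dim_DH_j(C;D)>0,$$
a contradiction. Thus $b_2^{(2)}(G)=0$.

Finally, $Y$ is aspherical or $G$ is trivial; see [JL, §2.4] for immersions and [AL, §5.2] for towers. So $\operatorname{cd}G\le2$, and $G$ is coherent by Theorem B. ∎

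**Remark 6.1.** Suppose that $Y$ is finite, and assume non-positivity only for towers built from infinite cyclic covers. Then $Y$ is aspherical and $G$ is locally indicable [AL, §5.2]. Suppose in addition that $D$ is the universal division ring of fractions of $\mathbb QG$. This holds when $G$ is residually (amenable and locally indicable) [J1].

The conclusions of Theorem A then persist. Lifting only through infinite cyclic covers gives $P\to C\to Y$ with $H_1(C,P;\mathbb Q)=0$, where the pair is formed using the mapping cylinder. By universality, the rank of a matrix over $D$ is at least the rank of its augmentation. Hence $H_1(C,P;D)=0$. So $H_1(C;D)=0$, and the proof concludes as before.

## 7. Independence of the characteristic

**Proof of Theorem D.** We may assume $G\ne1$. Fix a Conradian left order on $G$, which exists by local indicability. Let $V$ be the space of functions $G\to k$ with well-ordered support. By Gräter's theorem [Gr, Theorem 8.1 and Corollary 8.3], the left action of $kG$ on $V$ extends to a $D_k$-vector space structure.

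Let $I$ be the augmentation ideal of $kG$ and put $M=D_k\otimes_{kG}I$. This space has dimension $1+\dim_{D_k}H_1(G;D_k)$ and is spanned by the vectors $[g]=1\otimes(g-1)$. The $D_k$-linear maps $M\to V$ correspond to the cocycles $G\to V$. Hence $[g]$ lies outside the span of $[g_1],\dots,[g_m]$ exactly when some cocycle $c:G\to V$ vanishes at every $g_i$ but not at $g$.

As in the theory of ends, such a cocycle can be replaced by a set. We claim that $c$ exists if and only if there is a subset $U\subset G$ such that
$$g_iU=U\ \text{ for all } i,\qquad gU\ne U,\qquad hU\,\triangle\,U\ \text{ is well-ordered for all }h\in G.$$

Given $U$, take $c(h)=1_{hU}-1_U$. Conversely, given $c$, define $\phi:G\to k$ by $\phi(x)=c(x^{-1})(1)$. The cocycle identity gives $c(h)=h\phi-\phi$. Since $c(g)\ne0$, some level set $U$ of $\phi$ is not $g$-invariant. It is invariant under every $g_i$, and $hU\,\triangle\,U$ lies in the support of $c(h)$. This proves the claim.

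The condition on $U$ does not involve $k$. So the same finite families of vectors $[g]$ are linearly independent for $k$ as for $\mathbb Q$, and $\dim M$ is the same for both fields. ∎

By the Euler–Poincaré formula, it follows that all $L^2$-Betti numbers of the universal cover of a finite 2-complex with locally indicable fundamental group are the same over every field for which they are defined.
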